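\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\cF{\mathcal{F}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\om{\omega}

\begin{document}

\title[The self-repelling Brownian polymer equation]{The self-repelling Brownian polymer equation has a unique weak solution and no strong solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $dX_t=dB_t-\frac12\partial_x(W+L_t)(X_t)\,dt$, in which $L$ is the local time of the unknown process $X$ and $W$ is a given potential. Amit, Parisi and Peliti proposed it in 1983 with $W=0$, and so far it has been solved only for random $W$ of Brownian type. We prove weak existence and uniqueness in law for every continuous $W$ of linear growth, and we show that the mollified equations converge in law to the solution. At exit times, $e^{L}-1$ is distributed as the local time of a Brox diffusion. For $W=0$ this gives a limit law for the maximal displacement on the scale $t^{2/3}$. Finally we prove that, unlike the Brox equation, the polymer equation has no strong solution when $W$ is zero or a Brownian path.
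\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The ``true'' self-avoiding walk of Amit, Parisi and Peliti \cite{APP} is a random walk which prefers the sites it has visited least. Its counterpart in continuous time and space was written down formally in the same paper, and is now called the self-repelling Brownian polymer. Let $B$ be a standard Brownian motion on the line and let $W$ be a continuous function. The polymer with initial potential $W$ is the formal solution of
\begin{equation}\label{equation}
X_t=B_t-\frac12\int_0^t\big(\dot W(X_s)+\partial_xL_s(X_s)\big)\,ds ,
\end{equation}
where $L_s(x)$ is the local time of $X$ itself. The equation of \cite{APP} is the case $W=0$. Any other positive coefficient in front of $\partial_xL$ is reduced to the one above by Brownian scaling. A local time is no smoother in $x$ than a Brownian path, so the drift is a distribution. Moreover, this distribution depends on the whole past of the solution.

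Most of the literature deals with modifications of \eqref{equation}. In \cite{NRW} the drift is a function of $L$ and not of its gradient. Durrett and Rogers \cite{DR} replace $L$ by its convolution with a smooth kernel, and for positive definite kernels Tarr\`es, T\'oth and Valk\'o \cite{TTV} found an invariant Gaussian law for the environment seen from the particle. On the lattice, the walk with bond repulsion moves on the scale $t^{2/3}$ and converges to the true self-repelling motion (see \cite{Toth,TW,KP}). Motions with other self-interactions are studied in \cite{LST,Yu}. Along a Brownian path, the integral of $\partial_xL$ is a known object (see \cite{RW,Rosen}).

The first construction for \eqref{equation} itself is due to Giles and Gr\"afner \cite{GG}, and it is the work closest to ours. They take $W$ random, with a law absolutely continuous with respect to the invariant one, which is that of a two-sided Brownian motion. By the method of energy solutions they prove that the mollified polymers converge in the annealed sense, characterize the limit, and obtain superdiffusive bounds. The invariant measure is essential in this method, and they point out that the case $W=0$ is not covered. They also observe that the problem is subcritical, so that pathwise methods might in principle apply, and they leave this question undecided.

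If the term $\partial_xL$ is erased and $W$ is a Brownian motion, then \eqref{equation} describes the Brox diffusion \cite{Bro}. We recall its construction. For a continuous function $\Psi$ and a Brownian motion $\beta$, put $S(x)=\int_0^xe^{\Psi}$ and $A(t)=\int_0^te^{-2\Psi(S^{-1}(\beta_s))}ds$. The \emph{diffusion in the potential $\Psi$} and its local time are given by the It\^o-McKean formulas
\begin{equation}\label{IM}
Y_t=S^{-1}(\beta_{A^{-1}(t)}),\qquad L^Y_t(x)=e^{-\Psi(x)}L^\beta_{A^{-1}(t)}(S(x)).
\end{equation}
Its generator is $\frac12e^{\Psi}\partial_x(e^{-\Psi}\partial_x)$. Hu, L\^e and Mytnik \cite{HLM} gave a meaning to the Brox equation by using the local time to turn integrals along the path into Stratonovich integrals in space. They then removed the drift with the scale function $S$ and proved that the equation has a unique strong solution.

We carry this idea over to a potential which is produced by the path, and we obtain three results. First, \eqref{equation} has a weak solution, unique in law, for every continuous $W$ of linear growth. It is the limit in law of the mollified equations, whether or not the kernel is positive definite. Second, its local time at an exit time is an explicit function, in law, of the local time of a Brox diffusion. This identity is our proof of uniqueness, and it also yields the exponent $2/3$ for $W=0$. Third, the equation has no strong solution, either for $W=0$ or in the setting of \cite{GG}. Thus the mollified polymers driven by a given Brownian motion do not converge in probability.

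A scale function which evolves with the local time was used before by Lupu, Sabot and Tarr\`es \cite{LST} for a reinforced process, which they also relate to a diffusion in a random potential. For the third result we compare two solutions with nearly the same noise, a device of Tsirelson \cite{Tsi}. We bound the quadratic variation of their difference from below by averaging over short intervals, in the spirit of Barlow \cite{Bar}. In \cite{Bar}, and in the recent examples of \cite{HR}, strong existence fails because of a prescribed rough coefficient. Here the potential is as regular as in the Brox equation, and the cause is memory: a discrepancy between two solutions is recorded in their local times and acts on them again at later visits.

\textbf{Notations:} Filtrations satisfy the usual conditions, and local times are occupation densities with respect to Lebesgue measure. The exit time of $X$ from $(-K,K)$ is $T_K$. The H\"older norm $\|\cdot\|_{\alpha,E}$ of order $\alpha$ on a set $E$ includes the supremum norm. The letters $c,C$ stand for positive constants. We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ if also $y\lesssim x$.

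\section{Main results}
Throughout the paper $W$ is deterministic and continuous, and $|W(x)|\le C(1+|x|)$. For a continuous process $X$ with a jointly continuous local time $L$ we set
\[
U_t=W+L_t,\qquad V_t=e^{U_t},\qquad \si_t=V_t(X_t).
\]
Since $d_tV_t(x)=V_t(x)\,d_tL_t(x)$, the occupation formula reads
\begin{equation}\label{occ}
\int_s^t\psi(r,X_r)\si_r\,dr=\int_\RR\int_s^t\psi(r,x)\,d_rV_r(x)\,dx .
\end{equation}

To see what \eqref{equation} should mean, we look at the mollified equations. Let $\rho\ge0$ be an even $C^2$ function with support in $[-1,1]$ and integral one, and let $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$, $0<\eps\le1$. Let $W_\eps$ be $C^2$ functions, each with a derivative of at most linear growth, which tend to $W$ locally uniformly. The equation
\begin{equation}\label{approx}
X^\eps_t=B_t-\frac12\int_0^t\partial_xU^\eps_s(X^\eps_s)\,ds,\qquad
U^\eps_t(x)=W_\eps(x)+\int_0^t\rho_\eps(x-X^\eps_s)\,ds
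\end{equation}
has locally Lipschitz coefficients of linear growth, hence a unique strong solution. Put $V^\eps=e^{U^\eps}$ and $\si^\eps_t=V^\eps_t(X^\eps_t)$. For $\phi\in C^1_c(\RR)$, It\^o's formula gives
\begin{multline}\label{ito.eps}
d\int_{-\infty}^{X^\eps_t}\phi V^\eps_t\,dy=\phi(X^\eps_t)\si^\eps_t\,dB_t+\frac12\phi'(X^\eps_t)\si^\eps_t\,dt\\
+\Big(\int_{-\infty}^{X^\eps_t}\phi(y)V^\eps_t(y)\rho_\eps(y-X^\eps_t)\,dy\Big)dt .
\end{multline}
The derivative of the potential has disappeared, and the last integral sees half of the mass of $\rho_\eps$. This leads to the following definition.

\begin{definition}\label{def}
A \emph{(weak) solution} of \eqref{equation} is a pair $(X,B)$ on a filtered probability space with the following properties.
\begin{enumerate}[\rm(i)]
\item $B$ is an $(\cF_t)$-Brownian motion. The process $X$ is continuous and adapted, starts at $0$, and has a jointly continuous local time.
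\item For every $\phi\in C^1_c(\RR)$,
\begin{equation}\label{mp}
d\int_{-\infty}^{X_t}\phi V_t\,dy=\phi(X_t)\si_t\,dB_t+\frac12(\phi'+\phi)(X_t)\si_t\,dt .
\end{equation}
\end{enumerate}
If this holds only for $t\le T_K$, we speak of a solution up to $T_K$. A solution is \emph{strong} if $X$ is adapted to the completed filtration of $B$.
\end{definition}

\begin{theorem}[Existence and uniqueness in law]\label{thm.weak}
Equation \eqref{equation} has a solution $(X,B)$, and its law is unique. For every choice of $\rho$ and $W_\eps$ as above, $(X^\eps,B)$ converges in law to $(X,B)$ in $C(\RR_+;\RR^2)$ as $\eps\to0$.
\end{theorem}

The law is described by the next theorem. Here $\om$ is an independent two-sided Brownian motion with $\EE\,\om(x)^2=2|x|$.

\begin{theorem}[Duality with the Brox diffusion]\label{thm.dual}
Let $(X,B)$ be a solution, $S$ a finite stopping time, and $T=\inf\{t\ge S:X_t\notin(a,b)\}$. On $\{a<X_S<b\}$ we have $T<\infty$ almost surely and, conditionally on $\cF_S$,
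\[
\big(X_T,\;L_T-L_S\big)\overset{d}{=}\big(Y_\zeta,\;\log(1+L^Y_\zeta)\big).
\]
Here $Y$ is the diffusion in the potential $U_S+\om$ started at $X_S$, $\zeta$ is its exit time from $(a,b)$, and the law on the right is averaged over $\om$. If $S=0$ and $(a,b)=(-K,K)$, the same holds for solutions up to $T_K$.
\end{theorem}

Write $\om^*[x,y]$ for the maximum of $\om$ between $x$ and $y$, and define
\[
\mathcal A=\int_{-1}^1\big(\om^*[-1,y]\wedge\om^*[y,1]-\om(y)\big)\,
\one_{\{\om^*[0,y]<\om^*[0,-\operatorname{sgn}y]\}}\,dy .
\]
Almost surely $0<\mathcal A<\infty$.

\begin{corollary}\label{cor}
Let $W=0$. Then $K^{-3/2}T_K\to\mathcal A$ in law as $K\to\infty$. Equivalently, $t^{-2/3}\max_{s\le t}|X_s|\to\mathcal A^{-2/3}$ in law as $t\to\infty$.
\end{corollary}

\begin{theorem}[No strong solution]\label{thm.strong}
Suppose that $W$ is locally H\"older continuous of every order less than $1/2$. Then \eqref{equation} has no strong solution. In particular, $X^\eps$ does not converge in probability along any sequence $\eps\to0$.
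\end{theorem}

\begin{remark}
(i) By the Yamada-Watanabe argument, pathwise uniqueness fails in Theorem \ref{thm.strong}.

(ii) Almost every Brownian path $W$ satisfies our assumptions. The polymer with Dirac interaction of \cite{GG} is the annealed limit of equations of the form \eqref{approx}. Hence it is the average over $W$ of the laws in Theorem \ref{thm.weak}, and it is not a function of $(W,B)$.

(iii) We make no claim about the long time behavior of \eqref{approx} for a fixed $\eps$, and we do not prove a functional version of Corollary \ref{cor}.
\end{remark}

Section \ref{sec.prelim} collects some consequences of Definition \ref{def} and derives Theorem \ref{thm.weak}. Theorem \ref{thm.dual} and its corollary are proved in Section \ref{sec.dual}, which does not use Theorem \ref{thm.weak}. Section \ref{sec.strong} contains the proof of Theorem \ref{thm.strong}. Two technical propositions are postponed to Sections \ref{sec.tight} and \ref{sec.upper}.

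\section{Preliminaries and proof of Theorem \ref{thm.weak}}\label{sec.prelim}
Let $(X,B)$ be a solution. By \eqref{occ} and \eqref{mp}, $(-X,-B)$ is a solution for the potential $W(-\cdot)$. We define
\begin{gather*}
M_t=\int_0^t\si_s\,dB_s,\qquad N_t(a)=\int_0^t\one_{\{X_s>a\}}\si_s\,dB_s,\\
F^+_t(a)=\int_a^{X_t\vee a}e^{a-y}V_t(y)\,dy,\qquad F^-_t(a)=\int_{X_t\wedge a}^ae^{y-a}V_t(y)\,dy .
\end{gather*}

\begin{lemma}\label{lem.tanaka}
For $s\le t$ and $a\in\RR$,
\begin{gather}
\Big|M_t-M_s-\int_{X_s}^{X_t}V_s\,dy\Big|\le\int_s^t\si_r\,dr,\label{scale}\\
V_t(a)=V_0(a)-2N_t(a)+\Gamma_t(a),\label{tanaka}\\
dF^\pm_t(a)=\pm\one_{\{\pm(X_t-a)>0\}}e^{-|X_t-a|}\si_t\,dB_t+\tfrac12\,d_tV_t(a),\label{green}
\end{gather}
where $\Gamma_t(a)=2\int_a^{X_t\vee a}V_t-2\int_a^{0\vee a}V_0-\int_a^\infty(V_t-V_0)$.
\end{lemma}
\begin{proof}
By stopping at $T_K$ we may ignore the condition on the support of $\phi$. The choice $\phi=1$ gives \eqref{scale}, because $\int(V_t-V_s)\,dy=\int_s^t\si_rdr$. By \eqref{occ}, the last term of \eqref{mp} integrates to $\frac12\int(\phi'+\phi)(V_t-V_0)\,dy$. Since $V$ is continuous, \eqref{mp} extends by approximation to functions $\phi$ with a jump at $a$. The choices $\one_{\{y>a\}}$ and $e^{a-y}\one_{\{y>a\}}$ give \eqref{tanaka} and the formula for $F^+$. The formula for $F^-$ follows by reflection.
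\end{proof}

We use the jointly continuous version of $N$ provided by \eqref{tanaka}.

\begin{lemma}\label{lem.reg}
Let $W$ be as in Theorem \ref{thm.strong} and let $0<\gamma<1/4$. Almost surely, $X$ and $(t,x)\mapsto V_t(x)$ are locally H\"older of order $\frac12-\gamma$, and $X-B$ is locally H\"older of order $\frac34-\gamma$.
\end{lemma}
\begin{proof}
By stopping we may assume that $t$, $X$ and $L$ are bounded. Then
\[
\langle N(a)-N(a')\rangle_t\lesssim|a-a'|,\qquad \langle N(a)\rangle_t-\langle N(a)\rangle_s\lesssim t-s .
\]
By the Burkholder-Davis-Gundy (BDG) inequality and Kolmogorov's theorem, the H\"older norms of $M$ and $N$ of any order less than $1/2$ have all moments. The same follows for $X$ from \eqref{scale}, and then locally for $V$ from \eqref{tanaka}. In particular $\|\si_r-\si_s\|_{L^p}\lesssim|r-s|^{1/4-\gamma/2}$ for every $p$. By \eqref{scale},
\[
\si_s\big[(X-B)_t-(X-B)_s\big]=\int_s^t(\si_r-\si_s)\,dB_r-\int_{X_s}^{X_t}(V_s-\si_s)\,dy+O(t-s).
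\]
BDG and the Borel-Cantelli lemma show that the right side is almost surely $O(2^{-k(3/4-\gamma)})$, uniformly in $s\in2^{-k}\ZZ$ and $t\in[s,s+2^{1-k}]$. Any two times at distance at most $2^{-k}$ lie in one of these intervals.
\end{proof}

Let $L^\eps$ be the local time of $X^\eps$ and let $\theta^\eps$ be its exit time from $(-K,K)$. The following proposition is proved in Section \ref{sec.tight}.

\begin{proposition}\label{prop.tight}
Along any sequence $\eps\to0$, the laws of $(X^\eps_{\cdot\wedge\theta^\eps},L^\eps_{\cdot\wedge\theta^\eps},B,\theta^\eps)$ are tight, for locally uniform convergence and with $\theta^\eps\in[0,\infty]$. If $(X,L,B,\theta)$ is a limit point, then $T_K\le\theta$ and $(X,B)$ is a solution up to $T_K$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.weak}]
\emph{Uniqueness.} Fix $\delta>0$. Let $S_0=0$ and let $S_{k+1}$ be the first time after $S_k$ at which $|X-X_{S_k}|=\delta$. Since $X_{S_k}\in\delta\ZZ$, Theorem \ref{thm.dual} shows that $(X_{S_k},L_{S_k})_k$ is a Markov chain whose law does not depend on the solution. Moreover $S_k=\int L_{S_k}dx$, and $S_k\to\infty$ by continuity of $X$. So the chain determines $X$ up to an error $\delta$, and the law of $X$ is unique. Finally, \eqref{mp} expresses $M$, and hence $B=\int\si^{-1}dM$, as a functional of $X$.

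\emph{Existence and convergence.} By Theorem \ref{thm.dual}, a solution up to $T_K$ satisfies
\begin{equation}\label{exit}
T_K\overset{d}{=}\int_{-K}^K\log\big(1+L^Y_\zeta(x)\big)\,dx ,
\end{equation}
where the potential is $\Psi=W+\om$. We claim that this tends to infinity in probability as $K\to\infty$.

We may take $\Psi$ constant on each side of $[-K,K]$, so that $Y$ is recurrent. On $\{Y_\zeta=K\}$ and for $x\in[0,K-1]$, $L^Y_\zeta(x)$ is at least the local time at $x$ before $Y$ hits $x+1$. By \eqref{IM}, the latter is $2\xi_x\int_0^1e^{\Psi(x+s)-\Psi(x)}ds$, where $\xi_x$ is exponential with mean one. Jensen's inequality, used twice, bounds the integral in \eqref{exit} from below on this event by $(K-1)\log(1+e^{\chi})$, where
\[
\chi=\frac1{K-1}\int_0^{K-1}\Big(\log\xi_x+\int_0^1(\Psi(x+s)-\Psi(x))\,ds\Big)dx .
\]
The contribution of $\Psi$ to $\chi$ is at most $2\sup_{[0,K]}|\Psi|/(K-1)$ in absolute value, so $\sup_{K\ge2}\EE|\chi|<\infty$. The event $\{Y_\zeta=-K\}$ is treated in the same way, and the claim follows.

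By Proposition \ref{prop.tight}, $\limsup_{\eps\to0}P(\theta^\eps\le t)\le P(T_K\le t)$, which tends to $0$ as $K\to\infty$. Hence $(X^\eps,L^\eps,B)$ is tight, and its limit points are solutions up to every $T_K$. Uniqueness now gives the convergence.
\end{proof}

\section{Duality - Proof of Theorem \ref{thm.dual}}\label{sec.dual}
\begin{proof}[Proof of Theorem \ref{thm.dual}]
Fix a continuous $f>0$ on $[a,b]$. For a continuous function $\psi$, let $(u_t,v_t)$ solve
\begin{equation}\label{system}
u'=V_te^{\psi}v,\qquad v'=2fe^{-\psi}u,\qquad u(a)=0,\quad v(a)=1 .
\end{equation}
For $x\le y$, let $P_t(x,y)$ be the matrix which maps the values at $x$ of a solution of this linear system to its values at $y$. Its entries are nonnegative. With $\Psi=U_S+\psi$ we have $\frac12e^\Psi(e^{-\Psi}u_S')'=fV_Su_S$. So the Feynman-Kac formula for the diffusion in the potential $\Psi$ gives
\begin{equation}\label{FK}
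\frac{u_S(x)}{u_S(b)}=\EE_x\Big[\exp\Big(-\int fV_SL^Y_\zeta\,dy\Big);\,Y_\zeta=b\Big].
\end{equation}
For $S\le t\le T$ put
\[
E_t=\exp\Big(-\int f(V_t-V_S)\,dy\Big),\qquad R_t=E_t\frac{u_t(X_t)}{u_t(b)}\in[0,1].
\]
We show that the drift of $R$ vanishes when $\psi$ is averaged over the law of $\om$. In the first two steps we work up to the time
\[
\tau_n=(S+n)\wedge\inf\{t\ge S:X_t\notin(a+\tfrac1n,b-\tfrac1n)\text{ or }\sup\nolimits_{[a,b]}V_t\ge n\}.
\]

\emph{Step 1: smooth $\psi$.} By variation of constants and \eqref{occ}, for $s<t$,
\begin{equation}\label{duhamel}
\binom{u_t-u_s}{v_t-v_s}(y)=\int_s^t\one_{\{X_r<y\}}P_t(X_r,y)\binom10e^{\psi(X_r)}v_s(X_r)\si_r\,dr .
\end{equation}
In particular $du_t(b)=P_t^{11}(X_t,b)\phi_t(X_t)\si_t\,dt$, where $\phi_t=e^\psi v_t$. By \eqref{duhamel} and \eqref{system}, $t\mapsto\phi_t$ is Lipschitz with values in $C^1[a,b]$.

We have $u_t(X_t)=\int_a^{X_t}\phi_tV_t\,dy$. On each interval $[s,t]$ of a partition we apply \eqref{mp} to $\phi_s$. An $\cF_s$-measurable test function is allowed, by approximation with countably valued ones. The remaining term is $\int_a^{X_t}(\phi_t-\phi_s)V_t\,dy$. It is $O((t-s)\operatorname{osc}_{[s,t]}X)$, since $\phi_t=\phi_s$ to the left of $\min_{[s,t]}X$. Refining the partition, we obtain
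\[
d\,u_t(X_t)=\phi_t(X_t)\si_t\,dB_t+\big[\tfrac12(\psi'+1)\phi_t+fu_t\big](X_t)\,\si_t\,dt .
\]
Since $dE_t=-f(X_t)\si_tE_t\,dt$, the process $R$ is a martingale plus the integral of
\begin{equation}\label{drift}
E_t\si_t\,g_t(X_t)\big[\tfrac12\psi'(X_t)+\tfrac12-\Theta_t(X_t)\big]\,dt,
\end{equation}
where
\[
g_t(x)=\frac{e^{\psi(x)}v_t(x)}{u_t(b)},\qquad
\Theta_t(x)=\frac{P_t^{11}(x,b)u_t(x)}{u_t(b)}=1-\frac{P_t^{12}(x,b)v_t(x)}{u_t(b)} .
\]

\emph{Step 2: averaging.} Let $\delta<1/(2n)$ and take $\psi=k*\om$, where $k$ is a smooth even probability density on $[-\delta/2,\delta/2]$. We fix $t<\tau_n$ and $x=X_t$, and drop the index $t$. Let $\|\psi\|$ be the supremum norm on $[a,b]$. The functions $u$ and $v$ are increasing, so that
\[
ce^{-\|\psi\|}(y-a)\le u(y)\le Ce^{\|\psi\|}v(y),\qquad v(y)\le1+Ce^{\|\psi\|}u(y).
\]
Hence $g$, $u'/u$ and $v'/v$ are at most $C_ne^{2\|\psi\|}$ on $[a+\frac1{2n},b]$.

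The covariance of $\psi'(x)$ and $\psi(y)$ is $2h(y)$ plus a constant, where $h(y)=\int_{-\infty}^{y-x}k*k$. Adding a constant to $\psi$ does not change $g$. Gaussian integration by parts therefore gives
\[
\EE^\om[g(x)\psi'(x)]=2\,\EE^\om[D_hg(x)],
\]
where $D_h$ is the derivative with respect to $\psi$ in the direction $h$.

Write $h=h_0+h_1$ with $h_0=\one_{(x,\infty)}$. Adding $sh_0$ to $\psi$ leaves $v(x)$ unchanged and turns $u(b)$ into $P^{11}(x,b)u(x)+e^sP^{12}(x,b)v(x)$. Thus $D_{h_0}\log u(b)=1-\Theta(x)$. The function $h_1$ is bounded by one and vanishes outside $[x-\delta,x+\delta]$. By variation of constants and the positivity of $P$,
\[
|D_{h_1}\log u(b)|+|D_{h_1}\log v(x)|\le2\int_{x-\delta}^{x+\delta}\Big(\frac{u'}u+\frac{v'}v\Big)dy\le C_n\delta e^{2\|\psi\|}.
\]
As $h(x)=\frac12$, we get $D_h\log g(x)=\Theta(x)-\frac12+O(\delta e^{2\|\psi\|})$. Consequently the average of \eqref{drift} over $\om$ is $O(\delta)\,dt$.

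\emph{Step 3: conclusion.} Let $\bar R_t$ be the average of $R_t$ with $\psi=\om$. Letting $\delta\to0$, we find $\EE[\bar R_{\tau_n}|\cF_S]=\bar R_S$ by bounded convergence. As $n\to\infty$, $\tau_n$ increases to $T$. On $\{T<\infty\}$, $\bar R_{\tau_n}$ tends to $E_T\one_{\{X_T=b\}}$. On $\{T=\infty\}$ it tends to $0$, because $E_t\le e^{-c(t-S)}$. In view of \eqref{FK},
\[
\EE\big[e^{-\int f(V_T-V_S)};\,T<\infty,\,X_T=b\,\big|\,\cF_S\big]
=\EE^\om\EE_{X_S}\big[e^{-\int fV_SL^Y_\zeta};\,Y_\zeta=b\big].
\]
By reflection the same holds with $a$ in place of $b$. Adding the two identities and letting $f\downarrow0$ shows that $T<\infty$. Since $f$ is arbitrary, $(X_T,V_T-V_S)$ has the conditional law of $(Y_\zeta,V_SL^Y_\zeta)$. It remains to note that $V_T=V_Se^{L_T-L_S}$. The argument did not use the solution after time $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use \eqref{exit} with the potential $\sqrt K\om(\cdot/K)$, which has the law of $\om$, and we condition on $\om$. Let $s[x,y]$ be the integral of $Ke^{\sqrt K\om}$ over the interval between $x$ and $y$. For $x\ne y$ we have $K^{-1/2}\log s[x,y]\to\om^*[x,y]$.

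Let $0<|y|<1$. By \eqref{IM}, $Y$ visits $Ky$ before $\zeta$ with probability $s[0,-\operatorname{sgn}y]/s[y,-\operatorname{sgn}y]$. Given that it does, $L^Y_\zeta(Ky)$ is exponential with mean
\[
2e^{-\sqrt K\om(y)}\,s[-1,y]\,s[y,1]/s[-1,1].
\]
So for almost every $(\om,y)$, the variable $K^{-1/2}\log(1+L^Y_\zeta(Ky))$ converges in conditional mean to the integrand of $\mathcal A$. Its conditional expectation is at most $C+2\sup_{[-1,1]}|\om|$. Dominated convergence gives the first assertion. The second follows from $\{\max_{s\le t}|X_s|\ge K\}=\{T_K\le t\}$.
\end{proof}

\section{No strong solution - Proof of Theorem \ref{thm.strong}}\label{sec.strong}
\subsection{Two solutions with a common past}
Suppose that $X=\Phi(B)$ is a strong solution. By \eqref{occ}, $L_t(X_t)>0$ for almost every $t$. Hence there are $t_0>0$, $x_0\in\RR$ and $\ell>0$ such that
\[
\Omega_0=\{|X_{t_0}-x_0|\le\ell,\ L_{t_0}\ge\ell\text{ on }[x_0-3\ell,x_0+3\ell]\}
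\]
has positive probability. Put $J=(x_0-2\ell,x_0+2\ell)$.

Let $\hat B$ be an independent Brownian motion, let $(\cF_t)$ be the filtration of $(B,\hat B)$, and let $0<\eta\le1/2$. We define a Brownian motion $\bar B$ by
\[
\bar B=B\ \text{ on }[0,t_0],\qquad d\bar B=\sqrt{1-\eta^2}\,dB+\eta\,d\hat B\ \text{ after }t_0 .
\]
Then $\bar X=\Phi(\bar B)$ is a solution driven by $\bar B$, and $\bar X=X$ on $[0,t_0]$. A bar marks the objects associated with $\bar X$. Since $\bar B$ has the law of $B$ and tends to $B$, Lusin's theorem shows that
\begin{equation}\label{lusin}
\bar X\to X\quad\text{locally uniformly in probability as }\eta\to0 .
\end{equation}
We shall contradict this.

Let $\gamma\le1/100$ be a small positive number, to be fixed below, and put
\[
\mathcal H_t=\|X\|_{\frac12-\gamma,[0,t]}+\|X-B\|_{\frac34-\gamma,[0,t]}+\|V\|_{\frac12-\gamma,[0,t]\times[-K-1,K+1]} .
\]
Let $\kappa$ be the smallest of the following stopping times:
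\begin{itemize}
\item $T_K\wedge(t_0+1)$;
\item the first time at which $\mathcal H_t$, $\bar{\mathcal H}_t$ or $\|\hat B\|_{\frac12-\gamma,[0,t]}$ exceeds $H$;
\item the first $t\ge t_0$ at which $X_t\notin J$ or $\bar X_t\notin J$;
\item the time which equals $\infty$ on $\Omega_0$ and $t_0$ elsewhere.
\end{itemize}
We choose $K\ge|x_0|+3\ell$ large, and then $H$ large. By Lemma \ref{lem.reg}, with probability at least $P(\Omega_0)/2$ the event $\Omega_0$ occurs and the first two times are at least $t_0+1$. In that case the H\"older bounds keep both solutions in $J$ for a fixed time. Therefore
\begin{equation}\label{c0}
\EE(\kappa-t_0)^+\ge c_0>0\qquad\text{for all }\eta .
\end{equation}
Up to time $\kappa$, the functions $V$ and $\bar V$ lie between two positive constants on $[-K-1,K+1]$, and $L$ and $\bar L$ have bounded H\"older norms of order $\frac12-\gamma$.

We compare the two solutions by means of
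\[
D=X-\bar X,\quad G=V-\bar V,\quad Z=M-\bar M,\quad Z^+=N-\bar N,\quad Z^-=Z-Z^+ .
\]
They all vanish on $[0,t_0]$. For $t\le\kappa$, $G_t$ vanishes outside $J$, and
\begin{gather}
|D_t-D_s|\lesssim(t-s)^{3/4-\gamma}+\eta(t-s)^{1/2-\gamma}\qquad(s\le t),\label{modD}\\
\frac{d\langle Z\rangle_t}{dt}=\si_t^2+\bar\si_t^2-2\sqrt{1-\eta^2}\,\si_t\bar\si_t\ge(\si_t-\bar\si_t)^2+c\eta^2\qquad(t>t_0).\label{qv}
\end{gather}
Finally, let
\[
\tau(m)=\kappa\wedge\inf\Big\{t:\int_0^t|D_s|\,ds=m\Big\}.
\]
Our aim is to show that $\int|D|\,ds$ doubles quickly, however small it is.

In the rest of this section and in Section \ref{sec.upper} we assume $\eta^4\le m\le m_0$, where $m_0$ is a small constant, and we write $\tau=\tau(2m)$. The notation $x\preceq y$ means $x\le Cm^{-c\gamma}y$, where $c$ is a numerical constant and $C$ does not depend on $m$ or $\eta$. A term whose absolute value is $\preceq y$ is denoted by $\mathcal O(y)$.

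\begin{lemma}\label{lem.bounds}
For $t\le\tau$ and $a\in\RR$,
\begin{gather}
|D_t|\preceq m^{3/7},\qquad \int_0^\tau D_s^2\,ds\preceq m^{10/7},\qquad \Big|\int_a^\infty G_t\,dy\Big|\preceq m^{3/5},\label{b1}\\
Z_t=\int_{\bar X_t}^{X_t}V_t+\mathcal O(m^{3/5}),\qquad
Z^+_t(a)=-\frac12G_t(a)+\int_{\bar X_t\vee a}^{X_t\vee a}V_t+\mathcal O(m^{3/5}).\label{b2}
\end{gather}
Moreover, with $G^*=\sup_{t\le\tau}\sup_a|G_t(a)|$,
\begin{equation}\label{b3}
\EE\langle Z\rangle_\tau\preceq m^{6/7},\qquad \EE(G^*)^2\preceq m^{3/5}.
\end{equation}
\end{lemma}
\begin{proof}
Compare $D_t$ with its average over the preceding time interval of length $m^{4/7}$. By \eqref{modD} and $\eta\le m^{1/4}$, this gives the first bound in \eqref{b1}, and the second follows.

Let $p(x)=\int_{-\infty}^x(L_t-\bar L_t)\,dy=\int_0^t(\one_{\{X_s\le x\}}-\one_{\{\bar X_s\le x\}})\,ds$. Then $\int|p|\le2m$, and $p'$ is H\"older of order $\frac12-\gamma$. Convolution with an even mollifier of width $r$ shows that
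\[
|p|\lesssim m/r+r^{3/2-\gamma},\qquad |p'|\lesssim m/r^2+r^{1/2-\gamma}.
\]
With $r=m^{2/5}$ we get $|p|\preceq m^{3/5}$ and $|p'|\preceq m^{1/5}$. Now $G_t=p'\varphi$, where $\varphi=\int_0^1e^{sU_t+(1-s)\bar U_t}ds$ is H\"older of order $\frac12-\gamma$. Let $\tilde\varphi$ be its mollification at width $m^{4/5}$, so that $|\varphi-\tilde\varphi|\preceq m^{2/5}$ and $|\tilde\varphi'|\preceq m^{-2/5}$ on $J$. Then
\[
\int_a^\infty G_t=\int_a^\infty p'(\varphi-\tilde\varphi)-p(a)\tilde\varphi(a)-\int_a^\infty p\tilde\varphi'=\mathcal O(m^{3/5}).
\]
This proves \eqref{b1}. Subtracting the identities \eqref{tanaka} for the two solutions gives the formula for $Z^+$. The formula for $Z$ is the case $a\to-\infty$.

In particular $|Z_t|\preceq m^{3/7}$, so by BDG every $L^p$ norm of $\langle Z\rangle_\tau$ is $\preceq m^{6/7}$. Next,
\[
\langle Z^+(a)\rangle_\tau\le\langle Z\rangle_\tau+C\int_0^\tau\one_{\{|X_s-a|\le|D_s|\}}\,ds .
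\]
Cut $[0,\tau]$ into intervals of length $m^{4/5}$ and a shorter remainder. Let $d_j$ be the minimum of $|D|$ on the $j$-th full interval, so that $\sum_jd_j\le2m^{1/5}$. By \eqref{modD}, on this interval $|D|\le2(d_j\vee\nu)$ for a deterministic $\nu\preceq m^{3/5}$. The total time during which $|X-a|\le2\nu$ is $O(\nu)$. The time in the $j$-th interval during which $|X-a|\le2d_j$ is $\preceq d_jm^{2/5}$, by the H\"older continuity of $L$ in time. So the last integral is $\preceq m^{3/5}$.

By BDG and \eqref{b2}, every $L^p$ norm of $\sup_{t\le\tau}|G_t(a)|$ is $\preceq m^{3/10}$. We take $p=1/\gamma$, let $a$ run over a grid of mesh $m$ in $J$, and use the H\"older continuity of $G$. This proves \eqref{b3}.
\end{proof}

\subsection{The doubling time}
The martingale $Z$ is small, so $\si-\bar\si$ must be small most of the time. The next proposition transfers this to the difference of the two potentials at the same point. What matters is that the exponent exceeds one. The proof is given in Section \ref{sec.upper}.

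\begin{proposition}\label{prop.upper}
$\EE\int_0^\tau G_t(X_t)^2\,dt\preceq m^{1.01}$.
\end{proposition}

On the other hand, the discrepancy accumulated by time $\tau(m)$ makes $G^2$ of order $m$. The two facts are compatible only if $\tau(2m)$ comes soon after $\tau(m)$.

\begin{proposition}\label{prop.double}
$\EE[\tau(2m)-\tau(m)]\preceq m^{0.005}$.
\end{proposition}
\begin{proof}
All processes are stopped at $\tau$. Let $I_t=[X_t\wedge\bar X_t,X_t\vee\bar X_t)$. We use the following consequences of the definitions and of \eqref{b2}.
\begin{itemize}
\item For $a$ to the right of $I_t$: $dZ^+=0$, $dZ^-=dZ$ and $Z^+=-\frac12G+\mathcal O(m^{3/5})$.
\item For $a$ to the left of $I_t$: $dZ^-=0$, $dZ^+=dZ$ and $Z^-=\frac12G+\mathcal O(m^{3/5})$.
\item For $a\in I_t$: one of $dZ^\pm$ is $\si\,dB$ and the other is $-\bar\si\,d\bar B$.
\item For all $a$: $|Z^\pm_t(a)|\preceq|G_t(a)|+|D_t|+m^{3/5}$.
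\end{itemize}
By It\^o's formula, $\Pi=-Z^+Z^-$ can be written as $\Pi=q+\Xi$, where
\[
q_t(a)=\sqrt{1-\eta^2}\int_0^t\si_s\bar\si_s\one_{I_s}(a)\,ds,\qquad d\Xi=-Z^+dZ^--Z^-dZ^+ .
\]

Let $I\subset J$ be an interval. In the martingale $\int_I\Xi_t\,da$, the points outside $I_t$ contribute $\mathcal O(m^{3/5})\,dZ$, by \eqref{b1}. The points of $I_t$ contribute integrands against $dB$ and $d\bar B$ of size $\mathcal O(|D_t|(G^*+m^{3/7}))$. By BDG and Lemma \ref{lem.bounds},
\[
\EE\Big|\int_I\Xi_t\,da\Big|\preceq m^{3/5+3/7}+m^{3/10+5/7}\preceq m^{1.01}.
\]
The functions $a\mapsto F^\pm_t(a)$ are uniformly bounded and uniformly Lipschitz on $J$. Integration by parts in $a$ therefore gives
\begin{equation}\label{xi}
\EE\Big|\int_J\Xi_tF^\pm_t\,da\Big|\preceq m^{1.01}.
\end{equation}

Next, by \eqref{green} and \eqref{occ},
\begin{multline*}
\EE\int_J\Pi_tF^\pm_t\,da=\frac12\EE\int_0^{t\wedge\tau}\Pi_s(X_s)\si_s\,ds\\
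+\EE\int_J\int_0^tF^\pm_s\,dq_s\,da+\EE\int_J\langle\Xi,F^\pm\rangle_t\,da .
\end{multline*}
Since $|\Pi|\preceq G^2+D^2+m^{6/5}$, the first term is $\mathcal O(m^{1.01})$ by Proposition \ref{prop.upper}. On $I_s$ we have $F^\pm_s\lesssim|D_s|$, so the second term is $\mathcal O(m^{10/7})$. In the third term, the points of $I_s$ contribute $\mathcal O(m\,\EE(G^*+m^{3/7}))=\mathcal O(m^{1.3})$. By \eqref{b1}, the integral of $G_s(a)e^{-|X_s-a|}$ over any interval is $\mathcal O(m^{3/5})$. So the other points contribute $\mathcal O(m^{3/5}\EE\langle Z\rangle_\tau^{1/2})=\mathcal O(m^{36/35})$. Together with \eqref{xi} and $F^+_t(a)+F^-_t(a)\asymp|X_t-a|$, this yields
\begin{equation}\label{mass}
\EE\int q_t(a)|X_t-a|\,da\preceq m^{1.01}\qquad\text{for all }t .
\end{equation}

On $\{\tau(m)<\tau\}$ the measure $q_{\tau(m)}(a)\,da$ has mass at least $cm$. Let $a^*$ be its smallest median. Since $q$ increases in $t$, the integral in \eqref{mass} is at least $cm|X_t-a^*|/2$ for $\tau(m)\le t<\tau$. Hence
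\[
\EE\int_{\tau(m)}^\tau|X_t-a^*|\,dt\preceq m^{0.01}.
\]
The local time is bounded, so $\tau-\tau(m)\le Cr+r^{-1}\int_{\tau(m)}^\tau|X_t-a^*|\,dt$ for every $r>0$. Take $r=m^{0.005}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.strong}]
We fix $\gamma$ so small that Proposition \ref{prop.double} and \eqref{b3} give
\[
\EE[\tau(2m)-\tau(m)]\le Cm^{1/400},\qquad \EE\langle Z\rangle_{\tau(2m)}\le Cm^{3/4}.
\]
The second bound with $m=\eta^4$, combined with \eqref{qv}, shows that $\EE(\tau(\eta^4)-t_0)^+\le C\eta$. Let $\eta^4\le m_1\le m_0$. Summing the first bound over $m=2^j\eta^4\le m_1$, we obtain
\[
\EE(\tau(m_1)-t_0)^+\le C\eta+Cm_1^{1/400}.
\]
By \eqref{lusin}, $P(\tau(m_1)=\kappa)\to1$ as $\eta\to0$. So \eqref{c0} implies $c_0\le Cm_1^{1/400}$, which is false for small $m_1$. Hence there is no strong solution.

A limit in probability of $X^\eps$ would be adapted to the completed filtration of $B$, and it would be a solution by Theorem \ref{thm.weak}. This proves the last assertion.
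\end{proof}

\section{Proof of Proposition \ref{prop.tight}}\label{sec.tight}
We drop the superscript $\eps$ and work on a fixed time interval $[0,t_1]$, with $a\in[-K-1,K+1]$. There $V_t(a)$ increases in $t$ and is bounded below by a positive constant. Put $\Lambda_t(a)=\int_0^tV_s(a)\,d_sL_s(a)$. As in Lemma \ref{lem.tanaka}, \eqref{ito.eps} gives
\begin{multline}\label{tan.eps}
\frac12\Lambda_t(a)=\int_a^{X_t\vee a}V_t-\int_a^{0\vee a}V_0-N_t(a)\\
-\int_a^\infty\int_0^t\one_{\{y<X_s\}}\partial_sV_s(y)\,ds\,dy .
\end{multline}
For large $n$, let $\tau_n$ be the minimum of $\theta$, $t_1$ and the first time at which $\sup_a(V_t\vee\Lambda_t)\ge n$. In the first two steps all processes are stopped at $\tau_n$.

\emph{Step 1: regularity of $X$ and $\Lambda$.} We have $\int(V_t-V_s)\,dy\le n(t-s)$, and
\[
\langle N(a)-N(a')\rangle_t\le n^2|a-a'|,\qquad\langle N(a)\rangle_t-\langle N(a)\rangle_s\le n^2(t-s).
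\]
So the joint H\"older norm of order $1/3$ of $N/n$ is tight, uniformly in $n$ and $\eps$. The other terms on the right of \eqref{tan.eps} are $n$-Lipschitz in $a$. Thus
\begin{equation}\label{lam}
\sup_t|\Lambda_t(a)-\Lambda_t(a')|\le n\,\xi\,|a-a'|^{1/3},
\end{equation}
where $\xi$ is tight uniformly in $n$ and $\eps$. Taking $\phi=1$ in \eqref{ito.eps} gives $c|X_t-X_s|\le|M_t-M_s|+2n(t-s)$. Hence, for fixed $n$, the H\"older norms of order $1/3$ of $X$ are tight, and by \eqref{tan.eps} so are those of $(t,a)\mapsto\Lambda_t(a)$.

\emph{Step 2: regularity of $L$.} Fix $n$. Since $d_tL=e^{-U}d_tΛ$, the continuity of $L$ in time is controlled by that of $\Lambda$. For $r\le1$, let $\mu_t(r)$ be the supremum of $|L_s(a)-L_s(a')|$ over $s\le t$ and $|a-a'|\le r$. Let $\mu_W$ be a common modulus of continuity of the $W_\eps$ on $[-K-1,K+1]$. Then $\mu_W+\mu_t$ is a modulus of continuity of $U_s=W_\eps+\rho_\eps*L_s$ for $s\le t$. Write
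\[
d_t\big(L(a)-L(a')\big)=\big(e^{-U(a)}-e^{-U(a')}\big)\,d_t\Lambda(a)+e^{-U(a')}\,d_t\big(\Lambda(a)-\Lambda(a')\big).
\]
We integrate the last term by parts, using that $e^{-U(a')}$ is bounded and monotone in time. For $s<t$ this gives
\[
\mu_t(r)\le\mu_s(r)+C\big(\mu_W(r)+\mu_t(r)\big)\sup_a(\Lambda_t-\Lambda_s)+Cn\xi r^{1/3}.
\]
By Step 1, $[0,t_1]$ can be cut into a tight number of intervals on which $C\sup_a(\Lambda_t-\Lambda_s)\le\frac12$. By iteration, $\mu_{t_1}(r)$ is at most a tight multiple of $\mu_W(r)+r^{1/3}$. So the stopped local times are tight. It follows that, uniformly and in probability as $\eps\to0$,
\begin{equation}\label{close}
U-W-L\to0,\qquad \Lambda-e^W(e^L-1)\to0 .
\end{equation}

\emph{Step 3: removal of $\tau_n$.} Suppose that $\tau_n<\theta\wedge t_1$. By \eqref{close}, outside an event whose probability tends to $0$ with $\eps$, we have $\Lambda_{\tau_n}\ge n/2$ at some point. By \eqref{lam}, $\Lambda_{\tau_n}\ge n/4$ on an interval of length $(4\xi)^{-3}$. There $L_{\tau_n}\ge\log n-C$, again by \eqref{close}. Since $\int L_{\tau_n}da\le t_1$, this forces $(4\xi)^3\ge(\log n-C)/t_1$. Therefore
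\[
\lim_{n\to\infty}\limsup_{\eps\to0}P(\tau_n<\theta\wedge t_1)=0,
\]
and tightness follows.

\emph{Step 4: the limit.} Let $(X,L,B,\theta)$ be a limit point. Then $|X_\theta|=K$ if $\theta<\infty$, so $T_K\le\theta$. Up to $\theta$, $L$ is the local time of $X$. Also, $B$ is a Brownian motion in the filtration of $(X,B)$. The integrands of the stochastic integrals in \eqref{ito.eps} are continuous and adapted, and they converge in law jointly with $B$. Hence the integrals converge jointly with them \cite[Theorem 2.2]{KuP}. Since $V^\eps$ converges locally uniformly and $\rho$ is even, the last term of \eqref{ito.eps} tends to $\frac12\phi(X_t)\si_t\,dt$. Thus \eqref{mp} holds up to $\theta$.\qed

\section{Proof of Proposition \ref{prop.upper}}\label{sec.upper}
We return to the setting of Section \ref{sec.strong} and put
\[
w=m^{0.55},\qquad\lambda=m^{0.59},\qquad G^d_t(y)=V_t(y)-\bar V_t(y-d).
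\]
The quadratic variation of $Z$ controls $\si_t-\bar\si_t=G^{D_t}_t(X_t)$, whereas we need $G^0_t(X_t)$. We first show that the common past of the two solutions prevents their potentials from matching after a shift.

\subsection{Shifted potentials}
\begin{lemma}\label{lem.shift}
With probability at least $1-Cm^2$, for all $t_0\le t<\kappa$, $x\in J$ and $|d|\le\lambda$,
\begin{equation}\label{shift}
|d|\le\frac Cw\int_{x-w/2}^{x+w/2}G^d_t(y)^2\,dy+Cm^2 .
\end{equation}
\end{lemma}
\begin{proof}
Fix $x$ and $d$, with $r=|d|\ge m^2$, and let $I=[x-w/4,x+w/4]$. The function $\Gamma_t$ in \eqref{tanaka} is Lipschitz. So for $t\le\kappa$,
\[
G^d_t(y+r)-G^d_t(y)=n_t(y)+O(r),
\]
where $n(y)$ is the martingale with initial value $G^d_0(y+r)-G^d_0(y)$ and
\[
dn_t(y)=2\cdot\one_{(y,y+r]}(X_t)\si_t\,dB_t-2\cdot\one_{(y,y+r]}(\bar X_t+d)\bar\si_t\,d\bar B_t .
\]
In particular $|n_t(y)|\lesssim r^{1/2-\gamma}$.

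Before $t_0$ we have $\bar X=X$, so the two indicators are never both equal to one. If $t_0\le t<\kappa$, then $\Omega_0$ occurs, and hence $\langle n(y)\rangle_t\ge cr$ for $y\in I$. By It\^o's formula,
\[
\int_In_t(y)^2\,dy\ge c_1rw+Q_t,\qquad Q_t=2\int_I\int_0^tn_s(y)\,dn_s(y)\,dy .
\]
The integrands of $Q$ against $dB$ and $d\bar B$ are $O(r^{3/2-\gamma})$, and they vanish unless $X$ or $\bar X$ is within $w$ of $x$. So $\langle Q\rangle_\kappa\lesssim r^{3-2\gamma}w$, and the exponential martingale inequality gives
\[
P\big(\sup\nolimits_{t\le\kappa}|Q_t|\ge c_1rw/2\big)\le2\exp(-cwr^{2\gamma-1})\le2\exp(-cm^{-0.02}).
\]
Outside this event $\int_I(G^d_t(y+r)-G^d_t(y))^2dy\ge crw$, which implies \eqref{shift}. We take a union bound over $(x,d)$ in a grid of mesh $m^{10}$. The other values follow from the H\"older continuity of $V$ and $\bar V$.
\end{proof}

\subsection{Averaging over short time intervals}
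Let $R$ be a constant, chosen below. Define $s_0=t_0\wedge\tau$ and
\[
s_{k+1}=\tau\wedge(s_k+Rw^2)\wedge\inf\{t\ge s_k:|X_t-X_{s_k}|=w\}.
\]
If $s_k<\tau$, we call $[s,s']=[s_k,s_{k+1}]$ a block. By the H\"older continuity of $X$, the number of blocks is $\preceq w^{-2}$. By \eqref{modD}, $D$ varies by less than $\lambda/2$ on a block. We write $P_s$ and $\EE_s$ for conditioning on $\cF_s$. We first dispose of three kinds of blocks.
\begin{enumerate}[\rm(a)]
\item Blocks with $|D_s|>\lambda$. Their total length is at most $4m/\lambda$. By \eqref{b3}, their contribution to $\EE\int G_t(X_t)^2dt$ is $\preceq m^{0.6+0.41}=m^{1.01}$.
\item Blocks with $P_s(s'=\tau)>1/10$. Only one block ends at $\tau$, so their expected number is at most $10$. They contribute $O(w^2)=O(m^{1.1})$.
\item Blocks for which \eqref{shift} fails at $(t,x,d)=(s,X_s,D_s)$. By Lemma \ref{lem.shift}, they contribute $O(m^2)$.
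\end{enumerate}
The other blocks are called regular. Being regular is an event in $\cF_s$. We claim that on this event
\begin{equation}\label{block}
\EE_s\int_s^{s'}G_t(X_t)^2\,dt\preceq z+w^4,\qquad\text{where }z=\EE_s\big[\langle Z\rangle_{s'}-\langle Z\rangle_s\big].
\end{equation}

\emph{Occupation density of a block.} By \eqref{scale}, for small $m$ we have $M_t-M_s=\si_s(X_t-X_s)+O(w^{5/4})$ on the block. Therefore $\EE_s(X_{s'}-X_s)=o(w)$ and $\EE_s(s'-s)\le C_1w^2$, where $C_1$ does not depend on $R$. We take $R=10C_1$. A regular block then ends at one of the points $X_s\pm w$ with conditional probability at least $4/5$. Since the mean displacement is $o(w)$, it ends at each of them with conditional probability at least $1/4$. We apply \eqref{green} with $F^+$ for $y\ge X_s$ and with $F^-$ for $y\le X_s$, and obtain
\[
\EE_s[L_{s'}(y)-L_s(y)]\asymp(w-|y-X_s|)^+ .
\]
Put $d=D_s$ and $g=G^d_s$, and define $h\ge0$ by $w^2h^2=\int(w-|y-X_s|)^+g(y)^2\,dy$. Then
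\begin{equation}\label{h}
\EE_s\int_s^{s'}g(X_t)^2\,dt\asymp w^2h^2,\qquad |d|\lesssim h^2+m^2,\qquad\int_{X_s-w}^{X_s+w}|g|\preceq wh+w^2 .
\end{equation}
The second bound is \eqref{shift}. The third follows from the Cauchy-Schwarz inequality on $\{|y-X_s|\le w-w^2\}$.

\emph{Proof of \eqref{block}.} Subtracting the relations \eqref{scale} for the two solutions gives, on the block,
\[
Z_t-Z_s=\int_{X_s}^{X_t}g(y)\,dy+\int_{\bar X_t+d}^{X_t}\bar V_s(y-d)\,dy+O(w^2).
\]
Since $\bar V$ is bounded below, \eqref{h} implies
\[
|D_t-d|\preceq|Z_t-Z_s|+wh+w^2 .
\]
By the H\"older continuity of $V$ and $\bar V$ in both variables,
\begin{align}
g(X_t)^2&\preceq(\si_t-\bar\si_t)^2+|D_t-d|+w^2,\label{g1}\\
G_t(X_t)^2&\preceq g(X_t)^2+|d|+w^2.\label{g2}
\end{align}
We integrate \eqref{g1} over the block and use \eqref{h}, \eqref{qv} and Doob's inequality. This gives
\[
w^2h^2\preceq z+w^2(\sqrt z+wh+w^2),
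\]
and hence $w^2h^2\preceq z+w^4$ by Young's inequality. By \eqref{g2} and \eqref{h}, the left side of \eqref{block} is $\preceq w^2h^2+w^4$. This proves the claim.

\emph{Summation.} On a regular block $|D|\le2\lambda$, so $|Z|\le C\lambda$ by \eqref{b2}, provided $\gamma$ is small enough. The expected semimartingale local time of $Z$ at any level, up to time $\tau$, is at most $\EE|Z_\tau|\preceq m^{3/7}$. Summing \eqref{block}, we see that the contribution of the regular blocks is
\[
\preceq\EE\int_0^\tau\one_{\{|Z_t|\le C\lambda\}}\,d\langle Z\rangle_t+w^2\preceq\lambda m^{3/7}+m^{1.1}.
\]
Since $0.59+3/7>1.01$, the proposition follows.\qed

\end{document}
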